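# What the joint spectrum of a quantum integrable system determines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an inverse spectral theorem for integrable systems with any number of degrees of freedom and no global symmetry. Elliptic, focus-focus and hyperbolic singularities are all allowed. For simple nondegenerate systems, either smooth and non-hyperbolic with connected fibres or analytic and nonresonant, the joint spectrum modulo $o(\hbar)$ determines the system up to one cohomology class. The ambiguity vanishes for simple almost-toric systems in dimension four and for compact simple semitoric systems in every dimension. It cannot be removed in general: we construct exactly isospectral systems on infinitely many closed manifolds that are pairwise not homotopy equivalent. We also construct exactly isospectral, non-isomorphic semitoric systems, answering a question of Palmer, Pelayo and Tang.

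## 1. Introduction

Pelayo, Polterovich and Vũ Ngọc [PPV] recover the convex hull of the image of a classical system from the joint spectrum of its quantization. The question behind their work is [PV, Question 3.2]: *does the joint spectrum determine the integrable system itself?* The best previous answers are the following.

- Yes for toric systems (Charles–Pelayo–Vũ Ngọc [CPV]).
- Yes for generic Morse Hamiltonians with one degree of freedom (Vũ Ngọc [V3], Le Floch [LF]).
- Yes for simple semitoric systems in dimension four, from the spectrum modulo $O(\hbar^2)$ (Le Floch–Vũ Ngọc [LV], completing their earlier work with Pelayo).

With two or more degrees of freedom, these results need a global circle action and exclude hyperbolic singularities. With three or more, they cover only toric systems.

On the classical side, Tang [T] showed that the affine structure determines a four-dimensional semitoric system when the singular fibres are pinched once, but not in general. Whether non-isomorphic semitoric systems can be isospectral was asked in [PPT] and left open in [LV].

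### Setting

An *integrable system* is a proper map $F:M^{2n}\to U$ with Poisson-commuting components, where $U\subset\mathbb R^n$ is open. An *isomorphism* is a symplectomorphism $\Phi$ with $F'\circ\Phi=F$.

A covector $t\in T_c^*U$ acts on $F^{-1}(c)$ by the time-one flow $\varphi^t$ of $t\cdot F$. A 1-form $\alpha$ thus gives a map $\varphi^\alpha$, which is symplectic exactly when $\alpha$ is closed. A *leaf* is a connected component of a fibre, and $B$ is the space of leaves. A regular leaf $b$ over $c$ is a torus with *period lattice* $\Lambda_b=\{t:\varphi^t|_b=\mathrm{id}\}\subset T_c^*U$.

A *model* $q:X\to\mathbb R^n$ is a product of the following blocks.

| block | coordinates | component of $q$ |
|---|---|---|
| regular | $(s,y)\in\mathbb R^2$ | $y$ |
| elliptic | $z\in\mathbb C$ | $u=z\bar z/2$ |
| hyperbolic | $(x,\xi)\in\mathbb R^2$ | $w=x\xi\in\mathbb R$ |
| focus-focus | $(x,\xi)\in\mathbb C^2$ | $w=x\xi\in\mathbb C$ |

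Here $dy$ translates $s$ and $du$ rotates $z$. On the last two blocks $\omega=\mathrm{Re}(d\xi\wedge dx)$, and $\mathrm{Re}(t\,dw)$ acts by $(e^tx,e^{-t}\xi)$.

We call $F$ *nondegenerate* if every point has a symplectic chart $\psi:(X,0)\to M$ with $F\psi=q$ in suitable local coordinates on $U$. This is the Vey–Eliasson normal form [Ve, E], which we take as the definition. A nondegenerate system is *simple* if each leaf contains only one compact orbit. We consider two classes.

- **(S)** Smooth simple systems with connected fibres and no hyperbolic blocks.
- **(A)** Real-analytic simple systems, with analytic charts, that satisfy (N1) and (N2) below. All blocks and disconnected fibres are allowed.

When fibres are disconnected, the spectra of different tori are superposed. The two nonresonance conditions exclude accidental rational relations among their periods.

**(N1)** Two distinct families of tori over a ball of regular values do not have commensurable lattices throughout the ball.

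Call $c$ a *wall point* if $F$ has corank at most one over $c$ and the critical values near $c$ form a smooth hypersurface $\{f=0\}$. Each one-sided family of tori at $c$ converges to a leaf over $c$. By Proposition 3.4 its periods have the form $\alpha+\log|f|\,\alpha'$, with $\alpha,\alpha'$ analytic at $c$. Let $P$ be their $\mathbb Q$-span, a space of such expressions.

Two families are *resonant* if their spaces $P$ coincide. Three are *resonant* if their spaces are distinct, intersect in dimension $n-1$, and span dimension $n+1$. Families converging to a common leaf are always resonant, and we require the converse.

**(N2)** At a wall point, resonant families converge to a common leaf.

Let $\mathcal E$ be the sheaf on $B$ of functions that are locally smooth functions of $F$. Let $\mathcal A\subset\mathcal E$ consist of those whose time-one flow is the identity. The sheaf $\mathcal E$ is fine, so $H^1(B,\mathcal E/\mathcal A)=H^2(B,\mathcal A)$. For $\kappa$ in this group, the *twist* $F_\kappa$ is obtained by regluing $M$ over an open cover of $B$, using the time-one flows of a cocycle representing $\kappa$. This construction goes back to Duistermaat [D] and Zung [Z].

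A *quantization* of $F$ is a family of $n$ commuting self-adjoint operators with joint principal symbol $F$. They may be Berezin–Toeplitz operators on a closed Kähler manifold, or $\hbar$-pseudodifferential operators that are jointly elliptic at infinity. More generally, we allow any quantization whose joint spectrum $\Sigma_\hbar$ satisfies the rule (BS) of Section 2.

### Results

**Theorem 1.** *Let $F,F'$ be systems over $U$, both in (S) or both in (A). Suppose that, along a sequence $\hbar\to0$, the joint spectra of their quantizations lie within $o(\hbar)$ of each other on compact subsets of $U$. Then:*

1. *there is a homeomorphism $\beta:B\to B'$ over $U$;*
2. *near every leaf, $\beta$ is induced by an isomorphism of saturated neighbourhoods;*
3. *$F'$ is isomorphic to $F_\kappa$ for some $\kappa\in H^2(B,\mathcal A)$.*

Multiplicities are not used, and subprincipal symbols are arbitrary. Since $U$ is any open set, the theorem also applies to the part of a system over which the hypotheses hold.

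**Corollary 2.** *In Theorem 1, $F'$ is isomorphic to $F$ in each of the following cases.*

- *(a) $F$ is in (S) and $n=2$.*
- *(b) $F$ is in (S), $M$ is closed and connected, and $F_1,\dots,F_{n-1}$ generate an effective torus action.*
- *(c) $F$ is a product of analytic systems as in (b) and of asymmetric double wells. These are analytic Morse functions on $S^2$ with one saddle, whose two wells have different period functions.*

Case (a) needs neither a circle action nor compactness, and includes the spherical pendulum. Case (b) covers simple semitoric systems of every dimension. The products in (c) belong to (A) and exhibit every combination of blocks.

The next two theorems show that neither the twist nor the simplicity assumption can be removed.

**Theorem 3.** *There are closed symplectic six-manifolds $M_m$, $m\ge0$, with $H_1(M_m;\mathbb Z)=\mathbb Z^3\oplus\mathbb Z/m$, carrying systems in (S) with only elliptic singularities. They have Berezin–Toeplitz quantizations, in the spin$^c$ sense of [MM], any two of which have exactly the same joint spectrum, with multiplicities, for all large $k=1/\hbar$.*

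So the joint spectrum determines neither the first Betti number nor whether the phase space is Kähler.

For semitoric systems $(J,H)$, the customary notion of isomorphism also allows replacing $H$ by $f(J,H)$ with $\partial_2f>0$. The next theorem holds for this weaker equivalence.

**Theorem 4.** *For every $m$ there is a closed Kähler surface with $2^m$ pairwise non-isomorphic semitoric systems whose Berezin–Toeplitz quantizations have exactly the same joint spectrum, with multiplicities, for every $k$. If antisymplectic isomorphisms are also allowed, $2^{m-1}$ classes remain.*

We do not treat degenerate singularities or non-analytic hyperbolic ones. Nor do we claim that every twist has an isospectral quantization.

The proof of Theorem 1 uses no classification theorem. We present a neighbourhood of a leaf as a quotient of the model $X$, and show that the period lattices determine the equivalence relation. The use of logarithmic periods and flat corrections comes from Dufour–Molino–Toulet [DMT] and Vũ Ngọc [V2]. Higher-dimensional focus-focus asymptotics appear in Wacheux [W].

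## 2. From spectra to period lattices

Our only spectral input is the regular Bohr–Sommerfeld rule [Ch, V1, C2].

**(BS)** *Let $b_1,\dots,b_m$ ($m\geq0$) be the tori over a regular value $c$, and put $L_a=\{v:\langle\Lambda_{b_a},v\rangle\subset2\pi\mathbb Z\}$. There are vectors $v_a(\hbar)$ such that, on bounded sets, $\hbar^{-1}(\Sigma_\hbar-c)$ and $\bigcup_a(v_a(\hbar)+L_a)$ lie within $o(1)$ of each other.*

The rule is usually stated for one torus, but it is proved microlocally. The lattice condition is necessary for a nontrivial microlocal joint eigenfunction on a torus, and sufficient for a joint quasimode supported there. A joint eigenvector has mass on at least one of the tori, and a joint quasimode gives a nearby point of the spectrum. This gives the union.

Let $U_0$ be the open dense set of common regular values of $F$ and $F'$.

**Proposition 2.1.** *There is a unique isomorphism of coverings $\beta_0:B|_{U_0}\to B'|_{U_0}$ that preserves period lattices.*

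*Proof.* Fix $c\in U_0$. Along a subsequence the vectors $v_a(\hbar)$ converge modulo $L_a$, and likewise for $F'$. Hence
$$\bigcup_a(v_a+L_a)=\bigcup_b(v'_b+L'_b).$$
In class (S) each side has at most one term, and we are done.

In class (A), choose analytic bases of all the lattices over a ball in $U_0$. A rational linear relation between two bases holds either identically or on a nowhere dense set. By Baire's theorem, choose $c$ at which only the identical relations hold. By (N1), the lattices on each side are then pairwise incommensurable.

Cosets of incommensurable lattices meet inside an affine hyperplane, and finitely many hyperplanes cannot cover a coset of a lattice. So each $L_a$ is commensurable with exactly one $L'_b$. The set $(v_a+L_a)\setminus(v'_b+L'_b)$ is a union of cosets of the lattice $L_a\cap L'_b$. It is covered by finitely many hyperplanes, so it is empty.

By symmetry $L_a=L'_b$ at $c$, and hence throughout the ball. The matching is unique by (N1), so these local matchings agree. ∎

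In class (S), taking closures gives $B=F(M)=F'(M')=B'$. This proves Theorem 1(1) in that class.

## 3. A presentation of a simple leaf

In Sections 3–5 all maps and forms are analytic in class (A). Forms are considered on $q(X)=\{u_i\ge0\}$, smooth up to the boundary.

Call the hyperbolic and focus-focus blocks *unstable*, and index them by $j$. For hyperbolic $j$, the *flip* $\iota_j$ negates $(x_j,\xi_j)$. These flips generate a group $G$. For focus-focus $j$, put $\iota_j=1$.

A point of $q^{-1}(0)$ is *outgoing* if all $\xi_j$ vanish. Equivalently, its backward trajectory under $\sum\mathrm{Re}\,w_j$ converges.

Write $X_V=q^{-1}(V)$, where $V$ is a small product neighbourhood of $0$ that we shrink as needed. If $D$ is a polydisc about $0\in X$ and $V$ is small, then $\{t:\varphi^tp\in D\}$ is nonempty and convex for every $p\in X_V$. Hence a chart $\psi$ extends to a local symplectomorphism on all of $X_V$ by
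$$\psi(p)=\varphi^{-t}\psi(\varphi^tp).$$
Germs of automorphisms of the model extend in the same way.

**Lemma 3.1.** *A germ $\theta$ of a $q$-preserving symplectomorphism fixing $p\in q^{-1}(0)$ equals $\gamma\varphi^\alpha$, with $\gamma\in G$ and $\alpha$ a closed form near $0$.*

*Proof.* Blocks not vanishing at $p$ are locally isomorphic to regular blocks, so assume $p=0$.

Suppose first that there are no unstable blocks. Since $\theta$ commutes with the flows, it has the form $(s,y,z_i)\mapsto(s+a,y,e^{ib_i}z_i)$ with $a,b_i$ invariant. Restrict to real $z$ and apply Whitney's theorem on even functions. This shows that $a,b_i$ are smooth (or analytic) functions of $(y,u)$. So $\theta=\varphi^\alpha$, and $\alpha$ is closed because $\theta$ is symplectic.

In general, take an outgoing point $p^\circ$ near $0$ with all $x_j\neq0$. Its image is outgoing and has the same rank, so it equals $\gamma\varphi^tp^\circ$ for some $\gamma,t$. The first case gives $\theta=\gamma\varphi^\alpha$ near $p^\circ$, hence on the flow-out of that neighbourhood. In class (S) this flow-out is dense in $X_V$. In class (A), use analytic continuation. ∎

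Fix a leaf $N$ and a chart $\psi$ centred on its compact orbit $O$, of dimension $r$. In any model, the points of minimal rank in $q^{-1}(0)$ form a single orbit, the $s$-plane. So a point of minimal rank in an orbit closure in $N$ lies on a compact orbit.

By simplicity, every orbit in $N$ therefore accumulates on $O$, and $N=\psi(q^{-1}(0))$. By properness, for small $V$ the set $W=\psi(X_V)$ is the component of $F^{-1}(V)$ containing $N$. Thus
$$W=X_V/R,\qquad R=\{(p,p'):\psi p=\psi p'\}.$$

The points $s$ of the $s$-plane with $\psi(s)=\psi(0)$ form a lattice. By Lemma 3.1, each determines a unique *deck map* $\delta=\gamma\varphi^\alpha$ with $\delta(0)=s$ and $\psi\delta=\psi$. The deck maps form a group $\Delta\cong\mathbb Z^r$, and their flips $\gamma$ form a subgroup $\Gamma\subset G$. Let $T$ be the set of hyperbolic indices flipped by some element of $\Gamma$.

Flowing backwards to the $s$-plane and using the local injectivity of $\psi$, we see that

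$$\text{outgoing points with the same image differ by a deck map.}\tag{1}$$

Let $\tau_j$ be the symplectomorphism $(x_j,\xi_j)\mapsto(x_j^2\xi_j,1/x_j)$ from $\{x_j\ne0\}$ to $\{\xi_j\ne0\}$. It preserves $q$ and commutes with flows and flips.

**Lemma 3.2.** *For small $V$, the relation $R$ is generated by $\Delta$ and by maps*
$$\theta_j^\pm=\gamma_j^\pm\tau_j\varphi^{\alpha_j^\pm}\quad\text{on }\{\pm x_j>0\},$$
*where $\gamma_j^\pm\in G$. For focus-focus $j$ there is a single map, defined on $\{x_j\ne0\}$. For $j\in T$ the two maps have the same formula. For hyperbolic $j\notin T$, the flips $\gamma_j^\pm$ have the same $j$-th entry.*

*Proof.* Block $j$ vanishes exactly where $dw_j=0$. So $R$-related points have the same vanishing unstable blocks.

Let $p$ have $x_j=\pm1$ and all other coordinates zero, and let $p_t$ be its trajectory under $\mathrm{Re}\,w_j$. Since $N$ is compact, there are $t_l\to+\infty$ and a convergent sequence $p'_l$ with $\psi(p'_l)=\psi(p_{t_l})$.

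Suppose all $p'_l$ were outgoing. Then (1) gives $p'_l=\delta_lp_{t_l}$ with $\delta_l(0)$ bounded. Only finitely many $\delta_l$ occur, which contradicts $p_{t_l}\to\infty$. So some $p'_l$ has $\xi_j\neq0$, and has the form $\gamma\tau_j\varphi^tp$. Lemma 3.1 and flow invariance now give $\theta_j^\pm$ with $\psi\theta_j^\pm=\psi$.

If $j\in T$, take $\theta_j^-=\delta^{-1}\theta_j^+\delta$ for a deck map $\delta$ flipping $j$. If $j\notin T$ is hyperbolic, then by (1) the two maps land on opposite halves of the $\xi_j$-axis. This is the last assertion.

Let $R_0\subset R$ be the flow-invariant equivalence relation generated by these maps. Their inverses carry any point of $q^{-1}(0)$ to an outgoing point. By (1), every pair in $R$ over $0$ is therefore related by a word in the generators. Near that pair, $R$ is the graph of the word.

Choose compact neighbourhoods $K_1\subset\operatorname{int}K$ of $0$ with $N\subset\psi(\operatorname{int}K_1)$. By compactness, over small $V$ we have $W\subset\psi(K_1)$ and $R\cap K^2\subset R_0$. So each point of $K\cap X_V$ is $R_0$-equivalent to a point of $K_1$.

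Uniformly short flows map $K_1$ into $K$. The $R_0$-saturation of $K_1\cap X_V$ is therefore flow-invariant. It meets every orbit, so it is all of $X_V$. Hence $R=R_0$. ∎

We next use the simplicity of the neighbouring leaves.

**Lemma 3.3.** *If $I$ is a set of hyperbolic indices and $j\notin I$, then $\gamma_j^\pm|_I\in\Gamma|_I$.*

*Proof.* We use induction on $|I|$. For $i\in I$ we know that $\gamma_i^\pm|_{I\setminus i}\in\Gamma|_{I\setminus i}$. By the last two assertions of Lemma 3.2, there is a single sign $\sigma_i$ such that both $\gamma_i^\pm|_I$ lie in $\Gamma|_I$ after their $i$-th entries are multiplied by $\sigma_i$.

Take a value $c$ with $\operatorname{sgn}w_i=\sigma_i$ for $i\in I$ and all other coordinates zero. The components of $q^{-1}(c)$ are labelled by $\epsilon=(\operatorname{sgn}x_i)_{i\in I}$. Each contains one orbit $o_\epsilon$ of minimal rank, and $\psi(o_\epsilon)$ is compact.

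Only $\Delta$, the $\theta_i^\pm$ with $i\in I$, and their inverses are defined on these orbits. Since $\tau_i$ multiplies $x_i$ by $w_i$, they all change $\epsilon$ by elements of $\Gamma|_I$. So $\psi(o_\epsilon)=\psi(o_{\epsilon'})$ implies $\epsilon'\in\Gamma|_I\,\epsilon$.

On the other hand, $\theta_j^\pm$ shows that the components $\epsilon$ and $\gamma_j^\pm|_I\,\epsilon$ map into the same leaf. That leaf has only one compact orbit, and the claim follows. ∎

Put $\ell_j=\log|w_j|\,dw_j$ for hyperbolic $j$, and $\ell_j=\mathrm{Re}(\log w_j\,dw_j)$ for focus-focus $j$. Let $\Lambda^0=\{\alpha:\varphi^\alpha\in\Delta\}$. This group has a basis consisting of the $2\pi\,du_i$, the $2\pi\,d\,\mathrm{Im}\,w_j$ for focus-focus $j$, and $r$ forms whose $dy$-components at $0$ are independent.

**Proposition 3.4.** *We have $\Gamma=\langle\iota_j:j\in T\rangle$. There are signs $\sigma_j$, indexed by the hyperbolic blocks and arbitrary for $j\in T$, and a choice of generators such that the following hold.*

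*(a) Where $w_j\neq0$, we have $\theta_j^\pm=\varphi^{\ell_j+\alpha_j^\pm}$, with an extra factor $\iota_j$ when $j$ is hyperbolic and $\operatorname{sgn}w_j=-\sigma_j$.*

*(b) The tori in $W$ over a regular value in $F(W)$ are labelled by the signs of those hyperbolic $x_j$ with $j\notin T$ and $\operatorname{sgn}w_j=\sigma_j$.*

*(c) Over the connected set $V^\sigma$ of such values with signs $\sigma$, the torus with label $\epsilon$ has lattice*
$$\Lambda_\epsilon=\Lambda^0\oplus\bigoplus_j\mathbb Z(\ell_j+\alpha_j^{\epsilon_j}).\tag{2}$$

*(d) Suppose that the only singular block is one hyperbolic block. If $T=\emptyset$, three families converge to $N$. Their lattices are generated over $\Lambda^0$ by $\ell+\alpha^+$, by $\ell+\alpha^-$, and by $2\ell+\alpha^++\alpha^-$. Otherwise two families converge to $N$, and they have the same space $P$.*

*Proof.* Apply the first paragraph of the preceding proof to the set of all hyperbolic indices. It gives signs $\sigma_j$ for which composing the $\theta_j^\pm$ with deck maps yields (a). For $j\in T$, use the same deck map for both, so that $\alpha_j^+=\alpha_j^-$.

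The regular orbits of $X$ over a given value are labelled by $G$. Over $V^\sigma$ each $\theta_j^\pm$ preserves the orbits in its domain. By Lemma 3.2, the tori there are labelled by $G/\Gamma$, and their periods come from words with trivial total flip. This gives (2).

For $j\in T$, formula (2) gives $\Lambda_{\iota_j\epsilon}=\Lambda_\epsilon$, so $\iota_j\in\Gamma$ by (N1). Composing $\theta_j^\pm$ with a deck map $\iota_j\varphi^\alpha$ reverses $\sigma_j$. Part (b) now follows from (a).

In (d) with $T=\emptyset$, the maps $\theta^+$ and $\theta^-$ interchange the two orbits on the side $-\sigma$, so the additional period comes from $\theta^-\theta^+$. If $T\neq\emptyset$, the additional generators on the two sides differ by a form $\alpha$ with $\iota\varphi^\alpha\in\Delta$. Then $2\alpha\in\Lambda^0$. ∎

## 4. Recovering the leaf space

We prove Theorem 1(1) in class (A). The tori over values near $c$ are partitioned according to the leaf over $c$ to which they are close. Call $c$ *good* if $\beta_0$ matches the partitions for $F$ and $F'$. The tori over $U_0$ are dense, and the sets $W$ give neighbourhood bases. So $\beta_0$ extends to a homeomorphism over any open set of good values. It remains to show that every $c$ is good.

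Near $c$, consider the finitely many submanifolds $\{u_i=0\}$ and $\{w_j=0\}$ arising from the leaves of both systems over $c$. Let $E$ be the union of the focus-focus loci and of the intersections of distinct hypersurfaces in this list. It is an analytic set of codimension at least two.

A nearby value outside $E$ is, for each system, regular or a wall point. If it is a wall point for both, the hypersurfaces agree.

Such a value is good. Indeed, two or three families converging to one leaf of $F$ are resonant, by Proposition 3.4(d) and (N1). If the value is a wall point of $F'$, their images converge to one leaf by (N2). If it is regular for $F'$, no logarithms occur. The leaf of $F$ is then regular, and (N1) shows that the two image families continue each other. The same argument applies with $F$ and $F'$ exchanged.

Finally, $q^{-1}(E)$ has codimension at least two in $X$, because the critical set of $q$ does. So for each leaf over $c$, the set $W\setminus F^{-1}(E)$ is connected. Its leaves are mapped continuously into the disjoint union of the neighbourhoods of the leaves of $F'$ over $c$, hence into one of them. By symmetry, $c$ is good. ∎

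## 5. Recovering neighbourhoods of leaves

Let $N'=\beta(N)$. Charts at their compact orbits give two coordinate systems, $(y,u,w)$ and $(y',u',w')$, near the same value $c$.

### Step 1. The singular coordinates agree up to flat terms

The corners $\{u\ge0\}$ and $\{u'\ge0\}$ coincide as germs, since they are the images of $W$ and $W'$.

By (2), the covolumes of the period lattices are unbounded near a leaf exactly when that leaf has an unstable block. So $\beta$ preserves such leaves, and $\bigcup\{w_j=0\}=\bigcup\{w'_j=0\}$ within the corner.

These unions agree piece by piece. In class (A), compare irreducible components. In class (S), compare connected components of the nonsingular parts. After renumbering, the two models are therefore the same, and corresponding singular coordinates have the same zero sets.

Linear symplectic changes of chart realize $w'_j\mapsto-w'_j$ and $w'_j\mapsto\bar w'_j$. Arrange that $w'_j/w_j>0$ for hyperbolic $j$. Counting tori with Proposition 3.4(b) gives $T=T'$ and $\sigma_j=\sigma'_j$ for $j\notin T$. Choose the remaining signs equal too. Over $V^\sigma$, a lattice (2) for $F$ now equals a lattice (2) for $F'$. We extract three consequences.

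*Bounded periods.* These form $\Lambda^0$, which evaluation at $c$ embeds as a discrete group. The elements $2\pi\,du_i$ and $2\pi\,du'_i$ are primitive in $\Lambda^0$ and positively proportional at $c$. Hence $u'_i=u_i$.

*Monodromy.* Around a focus-focus locus, the image of the monodromy minus the identity is $2\pi\mathbb Z\,d\,\mathrm{Im}\,w_j$. Hence $\mathrm{Im}\,w'_j=\pm\mathrm{Im}\,w_j$.

*Logarithmic terms.* Approach $\{w_j=0\}$ along a ray $w_j=t\zeta$, $t\downarrow0$, in $V^\sigma$, with the other coordinates fixed. Along it, $w'_j/t$ is smooth and nonzero. Each period has the form $A(t)\log t+C(t)$ with $A,C$ smooth covectors. The Taylor series of $A$ is well defined, because $A\log t$ is smooth only if $A$ is flat.

By (2), these Taylor series form an infinite cyclic group, generated by that of $d\,\mathrm{Re}\,w_j$ and also by that of $d\,\mathrm{Re}\,w'_j$. So $\mathrm{Re}\,w'_j\mp\mathrm{Re}\,w_j$ is flat along $\{w_j=0\}$. The sign is constant by continuity.

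After changing signs, we have
$$u'=u,\qquad w'_j=w_j+e_j,$$
with $e_j$ real and flat along $\{w_j=0\}$. In class (A), $e_j=0$.

### Step 2. The coordinates can be made equal

Let $g$ be the coordinate change $(y,u,w)\mapsto(y',u',w')$. After a linear change in the regular blocks, assume $\partial y'/\partial y(0)=\mathrm{Id}$. Then $g_t=(1-t)\mathrm{id}+tg$ is an isotopy of germs, generated by a vector field
$$Y_t=\sum_ia_{i,t}\,\partial_{y_i}+\sum_je_{j,t}\,\partial_{\mathrm{Re}\,w_j}.$$
Here $a_{i,t}(0)=0$ and $e_{j,t}$ is flat along $\{w_j=0\}$. The Hamiltonian
$$h_t=-\sum_ia_{i,t}(q)\,s_i-\sum_je_{j,t}(q)\log|x_j|$$
is smooth, because $e_{j,t}(q)$ is flat along $\{x_j=0\}$. In class (A) it is analytic. Its vector field vanishes at $0$ and projects under $q$ to $Y_t$. So its time-one map $\chi$ satisfies $q\chi=gq$.

Replace $\psi'$ by $\psi'\chi$ and apply Section 3 to this new chart. We now have
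$$\psi:X_V\to W,\qquad\psi':X_V\to W',\qquad F\psi=F'\psi'=q.$$

### Step 3. The relations agree

Let $j\notin T$ be hyperbolic. By Lemma 3.2 and Proposition 3.4(a), two distinct tori over $V^\sigma$ converge to the same leaf as $w_j\to0$ exactly when their labels differ by $\iota_j$. Thus $\beta$ commutes with every $\iota_j$ on labels, so it acts on them by a fixed flip.

Compose $\psi'$ with that flip. Then $\beta(\psi o)=\psi'o$ for every orbit $o$ over $V^\sigma$. By continuity this also holds across any one wall $\{w_j=0\}$ with $j\in T$, since a leaf there has only one family on each side. On all these orbits, $\psi$ and $\psi'$ have the same periods.

Let $\theta$ be a deck map without flip, or one of the $\theta_j^\pm$. Over $V^\sigma$ it is the flow by a period, so $\psi'\theta=\psi'$ there. This identity extends to the whole connected domain of $\theta$, by density in class (S) and by analyticity in class (A).

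Now let $\delta$ be a deck map with flip $\iota_j$, $j\in T$. Across the wall $\{w_j=0\}$, the map $\delta\theta_j^+$ is the flow by a period. So $\psi'\delta\theta_j^+=\psi'$ there, and $\psi'\delta=\psi'$ follows by analyticity.

These maps generate $R$, so $R\subset R'$. By symmetry $R=R'$. The formula $\Phi\psi=\psi'$ therefore defines an isomorphism $\Phi:W\to W'$. It preserves period lattices, so it induces $\beta$ by the uniqueness in Proposition 2.1. This proves Theorem 1(2). ∎

## 6. Gluing

**Proof of Theorem 1(3).** Two of the local isomorphisms differ by an automorphism that preserves every leaf. Near a given leaf it preserves the unique compact orbit. By Lemma 3.1, it therefore lifts to $\gamma\varphi^\alpha$ on $X_V$.

It preserves the tori over $V^\sigma$, so $\gamma\in\Gamma$. Composing the lift with a deck map removes $\gamma$. Each transition map is thus locally the time-one flow of a function of $F$. The transition maps form a cocycle in $\mathcal E/\mathcal A$, and $F'$ is the corresponding twist of $F$. ∎

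**Proof of Corollary 2.** We show that $H^2(B,\mathcal A)=0$. In class (S), formula (2) gives $\mathcal A_b/\mathbb R=\Lambda^0$. So $\mathcal A$ is locally constant away from the set $Z$ of leaves with a focus-focus block.

(a) Triangulate the planar surface $B$ with the discrete set $Z$ among the vertices. The cohomology is computed by simplicial cochains with coefficients in the stalks. All coefficient maps from edges to triangles are isomorphisms.

No component of $B$ is a closed surface. So we can list the triangles in such a way that each has an edge lying on no earlier triangle, working towards the boundary or towards infinity. Solving successively on these edges shows that every 2-cochain is a coboundary.

(b) Let $J=(F_1,\dots,F_{n-1})$. By Atiyah's convexity and connectedness theorem, $B$ maps onto the polytope $J(M)$ with intervals as fibres. So $B$ is acyclic by the Vietoris–Begle theorem.

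Let $\mathcal K\cong\mathbb R\oplus\mathbb Z^{n-1}$ be the constant subsheaf of $\mathcal A$ given by constants and the torus action. The quotient $\mathcal A/\mathcal K$ is torsion-free, since an element of the torus acting trivially on an open set is trivial.

The rank of $\Lambda^0$ is $n$ minus the number of focus-focus blocks. So each leaf has at most one such block, and $\mathcal A/\mathcal K$ vanishes on $Z$. Off $Z$ it is the constant sheaf $\mathbb Z$, trivialized by the orientation of $\mathbb R^n$. Therefore
$$H^2(B,\mathcal A)=H^2(B,Z;\mathbb Z)=H^1(Z;\mathbb Z).$$

The points at which a focus-focus block vanishes form a closed symplectic submanifold $C$ of dimension $2n-4$. By simplicity, each fibre of $F:C\to Z$ is a single orbit. It is an orbit of the torus, because the components of $dJ$ span $\Lambda^0\otimes\mathbb R$ and $d\,\mathrm{Re}\,w$ acts trivially on $C$.

Hence the components of $C$ are symplectic toric manifolds. By Delzant's theorem $Z$ is a disjoint union of polytopes, so $H^1(Z;\mathbb Z)=0$.

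(c) The periods of two wells have the same logarithmic coefficient. They are therefore commensurable only if they are equal. This gives (N1), and shows that the three spaces $P$ at a saddle are distinct.

In a product, the spaces $P$ are direct sums over the factors. A resonant pair agrees in every factor, so its members continue each other. A resonant triple differs in exactly one factor, where it must be the triple at a saddle. This gives (N2).

The bases $B_i$ of the factors are compact and acyclic, and $\mathcal A/\mathbb R$ is the direct sum of the pullbacks of the $\mathcal A_i/\mathbb R$. By Vietoris–Begle, $H^2(B,\mathcal A)=\bigoplus H^2(B_i,\mathcal A_i)$. Each term vanishes, by (b) or because $B_i$ is a tree. ∎

## 7. Isospectral systems

### Proof of Theorem 3

We use the Kodaira–Thurston fibrations, as in [Z]. Let $Y_m$ be the principal $\mathbb R^2/\mathbb Z^2$-bundle over the torus $\{(y_1,y_2)\}=\mathbb R^2/\mathbb Z^2$, with connection forms satisfying $d\eta_1=m\,dy_1\wedge dy_2$ and $\eta_2=dx_2$. It is the product of a circle bundle of degree $\pm m$ and a circle, so $H_1(Y_m)=\mathbb Z^3\oplus\mathbb Z/m$. Put
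$$\omega=2\pi(dy_1\wedge\eta_1+dy_2\wedge\eta_2).$$

The second homology of the circle bundle is generated by the tori over the two coordinate circles, together with a section when $m=0$. The periods of $dy_1\wedge\eta_1$ on these are integers. So there is a line bundle $\mathcal L$ with curvature $-i\omega$.

Let $X_1,X_2$ generate the principal action. On sections of $\mathcal L^k$ define
$$U_j=e^{2\pi iy_j}\exp(k^{-1}\nabla_{X_j}).$$
These are Kostant's connection-preserving lifts of the translations by $1/k$. They commute because $\omega(X_1,X_2)=0$. For $k=1$ they cover the identity, so they are constants, and shifting the origin of $y$ makes these constants $1$. Then $U_j^k=1$ for every $k$. We obtain an action of $(\mathbb Z/k)^2$ on $\mathcal L^k$ covering a free action on $Y_m$.

Choose an invariant compatible almost complex structure, and let $\mathcal H_k$ be the kernel of the spin$^c$ Dirac operator. For large $k$ its odd part vanishes [MM]. The fields $X_1,X_2$ trivialize the complex tangent bundle, so the index theorem gives $\dim\mathcal H_k=k^2$.

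By the Lefschetz formula, every nontrivial group element has trace zero. So $\mathcal H_k$ is the regular representation. The joint spectrum of $(U_1,U_2)$ therefore consists of all pairs of $k$-th roots of unity, each once, *whatever the value of $m$*.

We check that $U_j$ is a Toeplitz operator with principal symbol $e^{2\pi iy_j}$. By the criterion [MM, Theorem 4.9], a family of operators on $\mathcal H_k$ is Toeplitz if its kernel has two properties:

- it is $O(k^{-\infty})$ off the diagonal;
- in normal coordinates rescaled by $\sqrt k$, it has a uniform expansion $k^2\sum_lk^{-l/2}Q_l\mathcal P$ with rapidly decaying remainders, where $\mathcal P$ is the model Gaussian kernel and $Q_l$ is a polynomial of parity $l$.

The projector onto $\mathcal H_k$ has such an expansion, with all derivatives [MM]. Put $\epsilon=k^{-1/2}$. In the rescaled coordinate $Z$ and the radial trivialization, $U_j$ substitutes $Z+\epsilon v(\epsilon Z,\epsilon^2)$ for $Z$ and multiplies by $a(\epsilon Z,\epsilon^2)$. Here $v$ and $a$ are smooth, because transport in $\mathcal L^k$ lasts only for time $1/k$. Moreover $a(0,0)=e^{2\pi iy_j}$. Taylor expansion preserves both the form of the expansion and its parity, which proves the claim.

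Now let $M_m=Y_m\times\mathbb{CP}^1$. Let $J:\mathbb{CP}^1\to[0,1]$ be the standard moment map, quantized by $\hat J$ with spectrum $\{0,1/k,\dots,1\}$. Define
$$F=\Big(\big(3+(1+J)\cos2\pi y_1\big)e^{2\pi iy_2},\ (1+J)\sin2\pi y_1\Big)\in\mathbb C\times\mathbb R.$$
This is $(y_1,y_2,J)$ followed by an embedding of $\mathbb T^2\times[0,1]$ in $\mathbb R^3$. So $F$ is in (S) and has only elliptic singularities.

Substitute $U_j$ for $e^{2\pi iy_j}$ and $\hat J$ for $J$. This gives three commuting self-adjoint Toeplitz operators with symbol $F$, whose joint spectrum does not depend on $m$. ∎

### Proof of Theorem 4

Complex conjugation preserves spectra but reverses the cyclic order of the pinch points in a fibre. The circle symmetry lets us apply it to one singular fibre at a time.

**The surface.** Blow up $\mathbb{CP}^1_z\times\mathbb{CP}^1_\zeta$ at $3m$ points $(z_{l,a},0)$, where $1\le l\le m$, $a=1,2,3$, and the $z_{l,a}$ are distinct and real. Let $E_{l,a}$ be the exceptional curves in the resulting surface $M$. For large $d$ the bundle
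$$\mathcal L=\mathcal O(d,d)\otimes\mathcal O\Big(-\sum l\,E_{l,a}\Big)$$
is ample. Rotation of $\zeta$ and complex conjugation lift to $\mathcal L$. By averaging, choose a positively curved metric invariant under both.

Normalize the moment map $J$ of the rotation to have image $[0,d]$. Its fixed set consists of two spheres, at $J=0$ and $J=d$, and of the nodes $p_{l,a}$ of the singular fibres of $z:M\to\mathbb{CP}^1$. Since $\mathcal L$ has degree $l$ on $E_{l,a}$, we have $J(p_{l,a})=l$.

**The systems.** Put
$$f_1=\frac{\mathrm{Re}\,z}{1+|z|^2},\qquad f_2=\mu(z)\frac{\mathrm{Im}\,z}{1+|z|^2}.$$
Here $\mu$ is conjugation-invariant and $C^2$-close to $1$. Then every function $\cos t\,f_1+\sin t\,f_2$ on $\mathbb{CP}^1$ has just two critical points, both nondegenerate extrema.

Choose smooth functions $\phi_l$ supported in $(l-\frac12,l+\frac12)$ and equal to $\pi/2$ near $l$. For $\varepsilon\in\{\pm1\}^m$, put $\phi_\varepsilon=\sum\varepsilon_l\phi_l$ and
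$$H_\varepsilon=\cos\phi_\varepsilon(J)\,f_1(z)+\sin\phi_\varepsilon(J)\,f_2(z).$$

We verify that $(J,H_\varepsilon)$ is semitoric.

- Off the fixed set, $(J,z)$ is a submersion and $z$ is a coordinate on the reduced surfaces. So all critical points there are transversally elliptic.
- On each fixed sphere, $z$ is a coordinate and $H_\varepsilon=f_1$. The singularities are elliptic, and have rank zero at the two extrema.
- At a node, $z-z_{l,a}=\zeta_1\zeta_2$ in holomorphic coordinates of weights $1,-1$. After rescaling, the quadratic parts of $J$ and $H_\varepsilon$ are $(|\zeta_1|^2-|\zeta_2|^2)/2$ and $\mathrm{Re}(C\zeta_1\zeta_2)$ with $C\ne0$. This is a focus-focus point.

Let $\lambda_{l,a}>0$ be the expansion rate of $H_\varepsilon$ at $p_{l,a}$, that is, the largest real part of an eigenvalue of the linearized flow. It is independent of $\varepsilon$ and proportional to $\mu(z_{l,a})$. Choose $\mu$ so that for each $l$ the three rates are distinct.

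**The systems are not isomorphic.** Let $\Phi$ be symplectic or antisymplectic, with
$$(J,H_{\varepsilon'})\circ\Phi=(J,f(J,H_\varepsilon)),\qquad\partial_2f>0.$$
It permutes the three nodes at level $l$ and multiplies their rates by the common factor $\partial_2f(l,0)$. As the rates are distinct, it fixes each node.

The fibre over $(l,0)$, divided by the circle action, is $\mathbb{RP}^1$ with three marked points. So $\Phi$ preserves each of its three arcs, together with their orientations. Near this fibre $H_\varepsilon=\varepsilon_lf_2$, so the flow traverses each arc in a direction given by $\varepsilon_l$.

A symplectic $\Phi$ preserves the direction of the flow, and an antisymplectic one reverses it. Hence $\varepsilon'=\varepsilon$ in the first case and $\varepsilon'=-\varepsilon$ in the second.

**The spectra coincide.** On $H^0(M,\mathcal L^k)$, let $\hat J$ be $1/k$ times the self-adjoint generator of the circle action. By Tuynman's formula it is a Toeplitz operator with principal symbol $J$. It commutes with the Toeplitz operators $\hat f_1,\hat f_2$ of $f_1(z),f_2(z)$. By the smooth functional calculus [C1],
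$$\hat H_\varepsilon=\cos\phi_\varepsilon(\hat J)\,\hat f_1+\sin\phi_\varepsilon(\hat J)\,\hat f_2$$
is a self-adjoint Toeplitz operator with principal symbol $H_\varepsilon$, commuting with $\hat J$.

Conjugation of sections is antiunitary. It commutes with $\hat J$ and $\hat f_1$, and anticommutes with $\hat f_2$. At each eigenvalue of $\hat J$ we have $\phi_{\varepsilon'}=\pm\phi_\varepsilon$, because the supports of the $\phi_l$ are disjoint. On each eigenspace of $\hat J$, the operators $\hat H_\varepsilon$ and $\hat H_{\varepsilon'}$ are therefore equal or antiunitarily conjugate. So the joint spectra coincide, with multiplicities. ∎
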